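# Construction of symplectic field theory by local perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short construction of the SFT cohomology, the rational SFT cohomology and the contact homology of a closed contact manifold, with marked points, and prove their invariance. The theorem is due to Ishikawa. We perturb the Cauchy–Riemann equation by a rule which sees only bounded pieces of a curve, so that compatibility with breaking is automatic. Only rigid, transversally cut out curves have to be glued.

## 1. Introduction

This paper gives a short construction of the symplectic field theory (SFT) of a closed contact manifold. Eliashberg, Givental and Hofer [EGH00] predicted that the holomorphic curves in a symplectization define a differential on a Weyl algebra, whose cohomology is a contact invariant. The obstacle is that the moduli spaces must be perturbed, and the perturbation of a broken curve must agree with those of its pieces.

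Pardon [Pa19] and Bao and Honda [BH23] overcame this for contact homology. Moreno and Zhou [MZ20] extended Pardon's method to a version of rational SFT, and Chanda and Hirschi [CH25] built global Kuranishi charts in genus zero. The polyfold approach is described in [FH18]. The only complete construction in all genera known to us is Ishikawa's [Is18]. We give a new proof of its main theorem.

**Theorem 1.1** ([Is18, Theorem 1.1]). *Let $(Y,\xi)$ be a closed cooriented contact manifold, and let $\overline K^0\subset H_*(Y;\mathbb Q)$ be a finite set of homogeneous classes. Counts of perturbed holomorphic curves define an algebra $H^*_{\rm SFT}(Y,\xi,\overline K^0)$, a Poisson algebra $H^*_{\rm RSFT}(Y,\xi,\overline K^0)$ and a supercommutative algebra $H^*_{\rm CH}(Y,\xi,\overline K^0)$. Up to isomorphism they depend only on $(Y,\xi,\overline K^0)$. Once cycles representing $\overline K^0$ are fixed, the isomorphisms between different choices are canonical.*

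The three groups are defined by the same limits as in [Is18]. That paper also treats Bott–Morse forms and general cobordisms. Theorem 1.1 needs neither, and we do not treat them or compare our counts with Ishikawa's. We use no result of [Is18] and no virtual fundamental chains. Apart from elementary elliptic theory, the inputs are the four standard results of Section 2.3.

Three features make the proof short.

The first is that the perturbation is local. We fix a countable list of compact model pieces of curves, called patterns. Whenever a piece of a curve resembles a pattern, we add an inhomogeneous term on that piece. The terms of a broken curve are then those of its components by definition, and nothing has to be extended from the boundary of a moduli space. The one delicate point is a cutoff function, constructed in Lemma 3.1.

The second is that transversality is achieved one stratum at a time, in ordinary Banach manifolds. We need no charts near nodal or multiply broken curves, no gluing at nodes, and no estimates of derivatives in gluing parameters.

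The third concerns homotopies. In a one-parameter family, several copies of one exceptional curve can appear at once. For this reason [Is18] uses continuous families of multisections, which require smooth corners. We instead let each piece choose independently between the two perturbations, with weights $1-\theta$ and $\theta$, or the segment between them, with weight $d\theta$. Since $d\theta^2=0$, only one piece moves at a time.

Much is borrowed.

- The algebra is from [EGH00], and buildings without floors are from [Pa19].
- Multivalued perturbations defined on stabilized universal curves go back to [FO99]; see also [Sa99]. Independent choices on different pieces resemble the grouped multisections of [Is18].
- Working stratum by stratum follows [CM07]. The closest work in spirit is [BH23], where perturbations are localized near the ends.
- The weights above are Whitney forms, and Section 4.1 imitates Conley's isolating neighborhoods.
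- Passing from finite truncations to the full structure follows [FOOO09].
- The idempotence argument in Section 7 and the use of inverse concordances in Section 8 follow [Is18, §10].

Section 2 fixes the setting. Section 3 constructs the perturbations, Section 4 proves compactness and transversality, and Section 5 treats gluing. Section 6 constructs the algebras, Section 7 treats homotopy and composition, and Section 8 proves independence of the choices.

## 2. The space of buildings

### 2.1. Targets

Let $\hat Y=\mathbb R\times Y$, with projections $\sigma$ (the height) and $\pi_Y$. We write $u-c$ for the translate of a map $u$ by $-c$.

A *cylindrical target* is a pair $y=(\lambda,J)$. Here $\lambda$ is a nondegenerate contact form for $\xi$. The almost complex structure $J$ on $\hat Y$ is $\mathbb R$-invariant, preserves $\xi$, is compatible with $d\lambda$ there, and sends $\partial_\sigma$ to a positive constant multiple of the Reeb field. For $c>0$ put $cy=(c\lambda,J)$. A closed orbit $\gamma$ has an action $A(\gamma)$, a multiplicity $m_\gamma$, and holomorphic *orbit cylinders* lying over it.

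A *concordance* $X$ from $y^+$ to $y^-$ is an almost complex structure $J$ on $\hat Y$, equal to $J^\pm$ for $\pm\sigma\gg0$, of one of two kinds.

- $X$ is *trivial*: $y^+=y^-$ and $J=J^\pm$.
- $J$ is compatible with $d(f\lambda^-)$, where $\partial_\sigma f>0$ and, for $\pm\sigma\gg0$, $f\lambda^-=\varphi_\pm(\sigma)\lambda^\pm$ with $\varphi_\pm\to1$.

The second kind exists whenever $\lambda^+>\lambda^-$. Any two concordances with the same ends are joined by a path, since the functions $f$ form a convex set.

Let $X^+,X^-,X$ be concordances from $y^+$ to $y^0$, from $y^0$ to $y^-$, and from $y^+$ to $y^-$. A *stretching family* is a path of concordances $X_\tau$, $\tau\ge0$, with $X_0=X$, such that for large $\tau$, $X_\tau$ agrees on $\pm\sigma\ge0$ with $X^\pm$ translated by $\pm\tau$. Such a family always exists. We add $X_\infty=(X^-,X^+)$ to it.

### 2.2. Curves and buildings

A *curve* is a connected closed nodal Riemann surface, with unordered marked points and positive and negative punctures, together with a map $u$ from the punctured surface to $\hat Y$. We require the following.

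- The map is of Sobolev class $H^{20}$ and converges exponentially to orbit cylinders at the punctures. It need not be holomorphic.
- Irreducible components without punctures have stable domains.

Nodes and marked points are called *special points*.

The *type* of a curve consists of its genus $g$, its number $m$ of marked points, and its asymptotic orbits $\Gamma^\pm$. Its *gap* is $A(\Gamma^+)-A(\Gamma^-)$. We allow only types with $\Gamma^+\neq\emptyset$ and gap $\ge0$. In a cylindrical target we also exclude unmarked cylinders of gap zero. Among holomorphic curves this omits only orbit cylinders in cylindrical targets, and closed constant curves. The latter contribute central terms to the Hamiltonian of [EGH00] and do not affect any differential.

A *building* is a connected directed acyclic graph with a curve at each vertex.

- In a concordance the vertices lie in $y^+$, $X$ or $y^-$. In $X_\infty$ they lie in $y^+,X^+,y^0,X^-$ or $y^-$.
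- Each vertex in a cylindrical target is taken modulo its own translations.
- An edge joins a negative and a positive puncture over the same cylindrical target and the same orbit $\gamma$. It carries one of the $m_\gamma$ *decorations*, that is, identifications of the two circles at infinity over $\gamma$.
- Unjoined positive and negative punctures lie over the top and the bottom target respectively.

The type of a building is that of the glued surface. A type has *level* $\le N$ if $g,m,A(\Gamma^+)\le N$. There are finitely many such types, and the vertices of a building of level $\le N$ have level $\le N$. Let $\epsilon$ be the least positive gap at level $\le N$ in the finitely many targets under discussion. The *complexity*
$$2g-2+m+\#\Gamma^++\#\Gamma^-+2\,\mathrm{gap}/\epsilon$$
is additive over vertices. It is nonnegative, and at least $1$ in a cylindrical target.

We use the usual topology (cf. [Pa19, §2]). Stabilize the domain of a building $b$ by auxiliary points, and regard its edges as nodes. Then $b_j\to b$ if the domains of the $b_j$ are identified with fibers of the local universal family tending to the central one, so that the following hold.

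1. Away from nodes and punctures, the maps converge in $H^{20}_{\rm loc}$ after the translations which identify the targets.
2. Sufficiently deep parts of the nodal necks eventually have images of arbitrarily small diameter.
3. Sufficiently deep parts of the other necks and of the ends are eventually arbitrarily $C^1$-close to orbit cylinders on each unit subcylinder, compatibly with the decorations.

This topology is first countable and Hausdorff. The space is a countable union of images of separable metric spaces, so sequentially compact subsets are compact.

### 2.3. Standard results

**(F1) Compactness** [BEHWZ03, §10], [We16, Lecture 9]. The holomorphic buildings of level $\le N$ in a cylindrical target, a concordance or a stretching family form a compact space. (We forget the floors and trivial cylinders of these references.)

**(F2) Decay** [HWZ02], [Pa19, §5], [MS12, §4.7]. Suppose a holomorphic map on $[-\ell,\ell]\times S^1$ is sufficiently $C^1$-close to orbit cylinders over $\gamma$ on each unit subcylinder. Then for $|s|\le\ell-1$ it differs from a single orbit cylinder by $O(e^{-\delta_0(\ell-|s|)})$, with all derivatives. The constants, including $\delta_0>0$, are independent of $\ell$. The same holds on half-cylinders. It also holds for maps of sufficiently small diameter, with a constant map in place of the orbit cylinder.

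**(F3) Index and orientations** [EGH00, §1.8], [BM04]; see also [We16], [Ba22]. The curves of a fixed type and nodal configuration form a *stratum*, covered by countably many Banach charts. In a chart, the domain is stabilized by points constrained to codimension two submanifolds, the complex structure varies in a finite-dimensional slice, and the ends carry a small exponential weight. The operator $\bar\partial$ is Fredholm of index $\operatorname{ind}-2\#\{\text{nodes}\}$, where $\operatorname{ind}$ is additive under gluing.

Each orbit has a $\mathbb Z/2$-graded orientation line $\mathfrak o_\gamma$. The deck group acts on it, nontrivially exactly when $\gamma$ is *bad*. After asymptotic markers are chosen, the orientation line of the linearized operator is canonically $\bigotimes_{\Gamma^+}\mathfrak o_\gamma\otimes\bigotimes_{\Gamma^-}\mathfrak o_\gamma^\vee$. Under the Koszul rule, disjoint union corresponds to tensor product, linear gluing to contraction, and an orbit cylinder to the identity.

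**(F4) Riemann surfaces** [RS06], [AB60], [ES70], [Hu97]. A stable nodal curve has an equivariant local universal family. Isomorphisms between two convergent sequences of stable curves subconverge. On a fixed surface, moduli, uniformizing maps and Poincaré metrics depend smoothly on a complex structure of a given Hölder class. When stable curves converge, their hyperbolic metrics converge smoothly away from the special points.

We also use (F4) for bordered surfaces without boundary nodes. For universal families this follows by doubling. For the Poincaré metric of the interior minus the special points, the Schwarz lemma gives local upper bounds. It also gives lower bounds, by embedding the surfaces in convergent closed stable curves punctured at any chosen boundary point. So every limit metric is complete, and is therefore the Poincaré metric.

## 3. Construction of local perturbations

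### 3.1. Windows

Let $u$ be a curve, $c\in\mathbb R$, and $k\geq2$ an integer. A *slab* of width $k$ at $c$ is a component $\Omega$ of $\{|\sigma u-c|\le k\}$ containing a point with $|\sigma u-c|\le k-1$, called a *root*. It is a *window* if none of its special points, and none of its critical points of $\sigma u$, has $|\sigma u-c|=k$.

A window is a compact bordered nodal surface. It continues to all nearby $c$ and all nearby buildings. We call a quantity attached to windows *local* if, near each window of each building,

- it is continuous, and $C^2$ in Banach charts, and
- it is determined by the restrictions of the complex structure and of $u-c$ to a fixed compact part of that vertex, including the nodal necks in that part.

A window is destroyed when a special or critical point reaches its boundary. The following cutoff vanishes before this happens.

**Lemma 3.1.** *There is a function $R(u,c,\Omega)\in[0,1]$ of slabs with the following properties.*

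1. *$R$ is local on windows.*
2. *Let $b_j\to b$, and let $\Omega_j$ be slabs of width $k$ with $R\ne0$ whose positions and roots converge to those of a slab $\Omega$ of $b$. Then $\Omega$ is a window and $\Omega_j\to\Omega$.*
3. *For fixed $u$ and $c$, we have $R=1$ for all large widths.*

*Proof.* Fix a root, and let $\Omega_k\subset\Omega_{k+1}\subset\cdots$ be the slabs containing it. Put $h_k=k-|\sigma u-c|$. Choose smooth functions $\Psi:(0,\infty)\to[0,\infty)$ and $\vartheta:[0,\infty)\to[0,1]$ such that $\Psi(x)=x^{-2}$ near $0$, $\Psi(x)=0$ for $x\ge1/100$, $\vartheta=1$ near $0$, and $\vartheta(x)=0$ for $x\ge1/2$.

Suppose $\Omega_l$ is a window, and let $g$ be the Poincaré metric of its interior minus the special points. For $k<l$ put
$$B_{kl}=\int_{\Omega_k}\Psi\bigl(h_k^2+|d(\sigma u)|_g^2\bigr)\,dA_g .$$
Let $T_{kl}=\vartheta(B_{kl})$ if $\Omega_k$ is a window, and $T_{kl}=0$ otherwise.

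*Step 1: if $\Omega_k$ and $\Omega_l$ are windows, $T_{kl}$ is local.* The integrand is bounded. Deep parts of cusps and necks have uniformly small area, by comparison with a punctured disc or an annulus. So (F4) gives continuity. In a Banach chart, straighten the moving boundaries. This is a $C^2$ operation losing a bounded number of derivatives, which is the reason for using $H^{20}$. Then apply (F4). Near a cusp we may differentiate under the integral, because the standard holomorphic cusp coordinate depends smoothly on the complex structure.

*Step 2: if $\Omega_l$ is a window of $b$ and $\Omega_k$ is not, then $T_{kl}=0$ nearby.* Otherwise there are $b_j\to b$ and windows $\Omega_{k,j}$ with $B_{kl}\le1/2$. The $g$-Hessian of the limiting height function is bounded on $\{h_k\ge-1/2\}\cap\Omega_l$, cusps included. On each compact set without special points, twice this bound holds for large $j$.

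Let $z\in\Omega_{k,j}$ lie in such a set, and suppose that $\mu=(h_k^2+|dh_k|^2)^{1/2}(z)$ is small compared with $1$ and with the injectivity radius. Then $\Omega_{k,j}$ contains a disc of radius comparable to $\mu$ on which $h_k^2+|dh_k|^2=O(\mu^2)$. Indeed, if $h_k(z)\ge\mu/2$, center the disc at $z$. Otherwise take it tangent to the level curve at $z$, on the side where $h_k$ increases. Hence $B_{kl}\ge\text{const}\cdot\mu^{-2}$.

Call a special or critical point of $b$ with $h_k=0$ an obstacle. On the circle $|x|=e^{-s}$ around a special obstacle, $\mu=O(se^{-s})$, while the injectivity radius is comparable to $1/s$. For fixed large $s$, the $\Omega_{k,j}$ therefore eventually miss this circle. Since they are connected and contain a root, they miss the region inside it. They likewise miss a neighborhood of the remaining obstacles.

But $\Omega_k$ contains an obstacle, and away from the obstacles it is a bordered nodal surface. So a path in $\{h_k>0\}$ joins the root to one of these neighborhoods. This path persists in $b_j$, a contradiction.

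*Step 3: definition of $R$.* Call $k$ *deep* if $\Omega_k$ is a window and each of its points with $h_k\le1/10$ is the center of a holomorphic unit disc $\iota$, lying in the interior of $\Omega_{k+1}$ minus the special points, with $|d(\sigma u\iota)(0)|>1/4$. By the Schwarz lemma, $|d(\sigma u)|_g>1/8$ at such points. So $T_{kl}=1$ for every window $\Omega_l$ with $l>k$. By the asymptotics, all large $k$ are deep for a given curve, and a fixed such $k$ stays deep for nearby buildings.

Put $R_k=1$ for all large $k$, and define by downward induction
$$R_k=\sum_{l>k}T_{kl}\,R_l\prod_{k<i<l}(1-R_i).$$
The weights $R_l\prod(1-R_i)$ sum to $1$ and vanish unless $\Omega_l$ is a window. Hence $R_k=1$ for every deep $k$, and the definition does not depend on where the induction starts.

Near a given building we may start the induction at one fixed deep width. Steps 1 and 2 then show inductively that $R_k$ is local if $\Omega_k$ is a window, and vanishes nearby otherwise. Set $R(u,c,\Omega_k)=R_k$. ∎

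### 3.2. Patterns

Let $v$ be a $C^\infty$ curve in a cylindrical target or a concordance. Take $k$ so large that $\Omega_0=\{|\sigma v|\le k\}$ is a window with $R=1$, and the part $|\sigma v|\ge k-2$ consists of half-cylinders very close to orbit cylinders. The group $G=\operatorname{Aut}(\Omega_0,v)$ is finite.

Choose the following $G$-invariantly.

- At least three points $z$ on each boundary circle, with small hypersurfaces $D_z\subset Y$ transverse to $\pi_Yv|_{\partial\Omega_0}$ at $z$.
- A local universal family $\mathcal C\to V$ of the resulting stable bordered surface, with metrics.
- A smooth extension $\tilde v$ of $v$ to $\mathcal C$, with values in $\mathbb R\times\mathbb R^M\supset\hat Y$.

Let $\Omega$ be a window of width $k$ at $c$ in a curve $u$. Let $\phi:\Omega\to\mathcal C_\beta$ be an isomorphism preserving the marked points, with $\pi_Yu(\phi^{-1}z)\in D_z$ for all $z$. Put $w=(u-c)\circ\phi^{-1}-\tilde v$ and
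$$\operatorname{err}(\phi)=|\beta|^2+\|w\|^2_{L^2(\mathcal C_\beta)}+\|w\|^2_{H^3(\mathcal C_\beta\cap\{|\sigma\tilde v|\ge k-2\})}.$$
For a small $\delta>0$, we call $(c,\Omega,\phi)$ a *match* if $\operatorname{err}(\phi)<\delta$. Its *cutoff* is $\chi=R\cdot\vartheta(\operatorname{err}/\delta)$. The group $G$ acts freely on matches and preserves $\chi$.

The last term of $\operatorname{err}$ gives $C^1$-control near the boundary, with two consequences. First, the intersections with the $D_z$ are transverse. So matches continue to nearby buildings and positions, and $\chi$ is local by (F4). Second, the boundary arcs between the points $\phi^{-1}z$ have images of definite length, so these points cannot collide when windows converge. By (F4) again:

($*$) If windows converge to a window, then matches on them with $\operatorname{err}\le\delta/2$ subconverge to a match.

For cylindrical $v$, two matches are *neighbors* if $|c-c'|\le1$ and $\Omega'$ is obtained from $\Omega$ by sliding the boundary through regular level circles. For $v$ in a concordance, we consider only matches at one prescribed position, and neighbors are matches with the same window.

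**Lemma 3.2.** *For small $\delta$ the following hold.*

1. *If $v$ is cylindrical, a window $C^1$-close to an orbit cylinder of its target has no match.*
2. *Neighbors satisfy $|c-c'|<1/4$, and $\phi'\phi^{-1}$ is close to a unique element of $G$.*
3. *Every match in $v$ whose window lies in $\operatorname{supp}R$ is a neighbor of $(0,\Omega_0,\mathrm{id})$.*

*The distances from $G$ in (2) and (3) tend to zero with $\delta$.*

*Proof.* (1) A match would force $\Omega_0$ to be an unmarked annulus with one positive and one negative end. Its gap is then positive. So the integrals of $\lambda$ over the two boundary circles of the window would differ by a definite amount, which is false near an orbit cylinder.

For (2) and (3), suppose first that $v$ is cylindrical. Its *landmarks* are its special points and the critical points of $\sigma v$. If there are none, $v$ is a cylinder of positive gap, and we take instead the level circles on which $\int\lambda$ is the mean of the two actions. The landmarks form a nonempty compact subset of $\{|\sigma v|<k-2\}$.

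Take pairs of neighbors with $\delta\to0$ and $c'-c\to d\ge0$. The maps $\phi'\phi^{-1}$ subconverge on the boundary collars, where both matches are $C^1$-close to the immersion $v$. Hence, by (F4), they subconverge to an isomorphism
$$\psi:\Omega_0\cap\{\sigma v\ge d-k\}\to\Omega_0\cap\{\sigma v\le k-d\}.$$
The $L^2$ term gives $v\psi=v-d$. So $\psi$ sends a lowest landmark to a landmark lower by $d$. Thus $d=0$ and $\psi\in G$, which proves (2).

Now take matches as in (3) with $\delta\to0$. By (1), Lemma 3.1 and ($*$), they subconverge to a match with $v\phi^{-1}=v+c$. A highest and a lowest landmark show that $c=0$. Hence $\Omega=\Omega_0$ and $\phi\in G$.

In a concordance the position is fixed, and the same limits apply without landmarks. ∎

By (2), being neighbors is an equivalence relation. We call a class an *occurrence*. It splits into $|G|$ *frames*, within each of which the maps $\phi'\phi^{-1}$ are close to the identity.

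Choose a finite-dimensional $G$-invariant space $E$ of smooth fiberwise one-forms on $\mathcal C\times Y$, with values in $\mathbb R\partial_\sigma\oplus TY$ and supported away from the nodes and the boundary. Give $E$ an invariant norm. All these choices together form a *pattern*. A *placement* of the pattern is a measure $\rho$ on $\mathbb R$. For a frame $f$ and $e\in E$ put
$$\nu(u;f,e)=\int\sum_{(c,\Omega,\phi)\in f}\chi\cdot\phi^*e(\,\cdot\,,\pi_Yu)\ \rho(dc).\tag{3.1}$$
An occurrence is *active* if it has a match with $\chi\ne0$ and $c\in\operatorname{supp}\rho$.

We use the following placements.

- In a cylindrical target, $\rho$ is Lebesgue measure.
- In a concordance, the patterns of $y^\pm$ get Lebesgue measure on $\pm[0,\infty)$. The patterns of the concordance itself get the Dirac mass at $0$.
- In $X_\tau$, the patterns of $y^+,y^0,y^-$ get Lebesgue measure on $[\tau,\infty)$, $[-\tau,\tau]$, $(-\infty,-\tau]$. Those of $X^\pm$ get the Dirac mass at $\pm\tau$. Each pattern of $X$ is used once for every integer $n\ge1$, with mass $\max(n-\tau,0)$ at $0$.

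In a concordance, including $X_\tau$ for finite $\tau$, we call a pattern *interior* if $\rho$ has compact support.

**Lemma 3.3** (locality). *Fix finitely many placed patterns and a building $b$. There is a finite set $I$ of occurrences in the vertices of $b$ which continue, with their frames, to distinct occurrences in every nearby building, and which include all active occurrences there.*

*Their terms (3.1) are local. They have the form $n(z,\pi_Yu(z))$, where $n$ is bounded in $C^\infty$ for bounded $e$ and is supported in a fixed compact set without nodes.*

*Proof.* Take matches with $\chi\neq0$ and $c\in\operatorname{supp}\rho$ in $b_j\to b$. Their roots cannot go infinitely deep into an end or a Reeb neck, by Lemma 3.2(1) or because the position is bounded. By Lemma 3.1(2) and ($*$), the matches subconverge to a match in a vertex of $b$. The set of all such limits is compact, so it meets only finitely many occurrences. Lemma 3.2(2) shows that lying in the same occurrence, or in the same frame, is an open and closed condition.

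Near the positions in question, $\rho$ eventually equals the placement used for that vertex, apart from its continuous dependence on a finite $\tau$. Finally, $\phi$ is holomorphic, so interior estimates control all its derivatives on the support of $e$. ∎

In particular, in a Banach chart (3.1) is a $C^2$ map into $H^{20}$ with locally fixed compact support. Its derivative is therefore compact as an operator into $H^{19}$.

**Lemma 3.4.** *Each target has a countable list of patterns with the following property. Let $u$ be a $C^\infty$ curve, and let $\eta$ be a smooth one-form along $u$ with compact support away from the nodes. For every $\epsilon>0$, some pattern in the list has exactly one active occurrence in $u$, and for each of its frames $f$, some $\nu(u;f,e)$ is within $\epsilon$ of $\eta$.*

*Proof.* Take $v=u$, take $k$ large, and let $E$ be spanned by the $G$-orbit of an extension of $\eta$. By Lemma 3.2(3), (3.1) divided by $\int\chi\,d\rho$ tends to $e|_v$ as $\delta\to0$ for the frame of the identity. For the other frames, translate $e$ by $G$.

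By Lemma 3.3 the property persists for nearby pairs $(u,\eta)$. Apply the Lindelöf property to these pairs in each of countably many charts, for $\epsilon=1,\frac12,\frac13,\dots$ ∎

We fix such lists. The list of a concordance can be chosen to depend only on its ends.

## 4. Compactness and transversality

In this section and the next, the level $N$ is fixed.

### 4.1. Isolating sets

We have no energy bound for the perturbed equation, so we single out the solutions near the holomorphic buildings.

Consider one target or stretching family, with placed patterns $P_1,P_2,\dots$, and positive numbers $r=(r_1,r_2,\dots)$. Let $Z_n(r)$ be the space of buildings of level $\le N$ whose vertices satisfy
$$\Bigl(du-\sum_i\nu(u;f_i,e_i)\Bigr)^{0,1}=0.\tag{4.1}$$
Here $i$ runs over the occurrences of $P_1,\dots,P_n$, the $f_i$ are frames, and $e_i$ is any vector with $|e_i|\le r_j$ when $i$ is an occurrence of $P_j$. Solutions are $C^\infty$. By Lemma 3.3, $Z_n(r)$ is closed.

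It is also locally compact. Near a building $b$, Lemma 3.3 bounds the inhomogeneous terms and confines them to a fixed compact part of the domain. On that part, elliptic estimates give convergent subsequences. On the necks and ends the maps are holomorphic, and (F2) gives conditions 2 and 3 of convergence.

An *isolating set* is a set $S\subset\bigcup_nZ_n(r)$ containing $Z_0$ such that each $S\cap Z_n(r)$ is compact and open in $Z_n(r)$. It restricts to an isolating set for any smaller $r$.

**Lemma 4.1.** *Isolating sets exist for suitable $r$. Any two agree after $r$ is decreased. After $r$ is decreased further, a building lies in $S$ if and only if each vertex lies in the isolating set of its own target.*

*Proof.* The set $S_0=Z_0$ is compact by (F1). Suppose $S_n$ is given. In $Z_{n+1}(r_1,\dots,r_n,1)$ choose a compact neighborhood $Q$ of $S_n$ with $Q\cap Z_n=S_n$. The frontier of $Q$ is compact and misses
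$$Z_n=\bigcap_{t>0}Z_{n+1}(r_1,\dots,r_n,t).$$
So it misses $Z_{n+1}(r)$ for small $r_{n+1}$. Put $S_{n+1}=Q\cap Z_{n+1}(r)$.

The symmetric difference of two isolating sets is compact in each $Z_n(r)$ and misses $Z_0$. The same argument removes it, decreasing one $r_n$ at a time.

Finally, there are finitely many graphs with types at their vertices. For each of them, joining buildings along the graph is a continuous proper map. On its domain, the conditions "the result lies in $S$" and "every piece lies in its isolating set" define two isolating sets. Apply the uniqueness argument to them. ∎

From now on all solutions are required to lie in $S$.

A *coefficient vector* is a finitely supported sequence $a=(a_j)$ with $a_j\in E_{P_j}$. It is *small* if $|a_j|<r_j$ for all $j$. The small vectors form a convex set. Finitely many smallness conditions can be imposed at once, by taking the termwise minimum of the sequences $r$.

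### 4.2. Transversality

Let $\Lambda$ be the de Rham algebra of $[0,1]$, with coordinate $\theta$. If $w$ is a chain with $\partial w=z^1-z^0$, then
$$(1-\theta)z^0+\theta z^1+d\theta\,w\tag{4.2}$$
is a closed element of $\Lambda\otimes C_*$.

The *data* of our problem are chains of this form. For each $x\in\overline K^0$ we take smooth singular cycles $x^0,x^1$ representing $x$, and a chain between them. For each pattern we take the points $a^0_j,a^1_j$ and the segment between them, where $a^0,a^1$ are small coefficient vectors. Data are *constant* if $z^0=z^1$ and $w=0$. In a concordance, only the coefficients of interior patterns are allowed to be nonconstant.

A *labelling* of a curve chooses

- for each marked point $z$, one of these simplices $\alpha$ or a face of it, and a point $y$ in its domain;
- for each occurrence $i\in I$, a frame $f_i$, one of the three cells of (4.2), and a point $e_i$ of that cell.

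At most one occurrence may use its segment. A *solution* is a labelled curve satisfying (4.1) and $\pi_Yu(z)=\alpha(y)$ at each marked point.

Its *weight* is the product of the coefficients in (4.2) of the chosen cells, a variable $t_x$ for each marked point constrained by $x$, and a factor $1/|G|$ for each occurrence. The weights of the point labels of an inactive occurrence sum to $1$. So enlarging $I$ will not affect any count.

The *dimension* $d$ of a solution is $\operatorname{ind}-\sum\operatorname{codim}\alpha$, plus $1$ if a segment is used, minus $1$ in a cylindrical target. We do not subtract anything for nodes. For a building with $v$ cylindrical vertices,
$$d=\sum d(\text{vertices})+\begin{cases}v-1&\text{in a cylindrical target,}\\ v&\text{otherwise.}\end{cases}\tag{4.3}$$

Call a solution *critical* if $d\le0$, or if $d=1$ and it has a node. The data are *regular* if all critical solutions are transverse in their strata; for a concordance we require this of its ends as well. Equivalently, every critical solution is transverse, has no node, and has $d=0$. By (4.3) there is then no broken critical solution, so the solutions with $d=0$ are finite in number.

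**Lemma 4.2.**

1. *Regularity, and the signed weighted count of solutions with $d=0$, persist under sufficiently small changes of finitely many coefficients, and of a finite $\tau$.*
2. *Any data can be made regular by adding the same arbitrarily small vector to $a^0$ and $a^1$. In a concordance with regular ends, interior patterns suffice.*

*Proof.* (1) follows from compactness, Lemma 3.3 and the implicit function theorem.

For (2), order the finitely many strata by increasing complexity, and then by decreasing number of nodes. Suppose the strata before a given one are regular. As in (1), this persists under small changes.

A limit of critical solutions in the given stratum cannot have more nodes, by hypothesis. It cannot be broken, by (4.3), since its vertices have smaller complexity or lie in the ends. So these solutions form a compact set, and for nearby coefficients they stay near this set.

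At each of them, the cokernel is spanned by smooth forms with compact support away from the nodes. To see this, solve the linear Cauchy–Riemann equation near each node by a section vanishing at the node, and cut it off. The terms (3.1) vanish near the nodes, so every form is congruent, modulo the image, to one vanishing near them.

By Lemma 3.4 and compactness, finitely many coefficients make the universal linearization surjective along the compact set, for every choice of frames. Sard's theorem, applied to the finitely many choices of cells and frames in finitely many charts, completes the step. ∎

## 5. Gluing

Let $b$ be a solution building whose vertices are transverse, have no nodes, and have $d=0$. Assume it is of one of three kinds:

- **(A)** two vertices in a cylindrical target;
- **(B)** a building in a concordance with exactly one cylindrical vertex;
- **(C)** a building in $X_\infty$ with no cylindrical vertex.

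In each case all edges run from an upper set of vertices to a lower set. Order the marked points and the unjoined punctures, and choose asymptotic markers at these punctures. Then $b$ has no automorphisms.

**Proposition 5.1.** *The unbroken solutions near $b$, with labels continuing those of $b$, form a single arc $u_h$, $h\gg0$, converging to $b$. Here $h$ is the height of the upper vertices above the lower ones, and $h=2\tau$ in case (C). Each $u_h$ is transverse with $h$ fixed, and its sign is given by linear gluing.*

*Proof.* *Setup.* Near an orbit cylinder, pass to the $m_\gamma$-fold cover. Use coordinates $(w,z)$, with $w\in\mathbb C/i\mathbb Z$ and $z$ normal, in which the cylinder is $\zeta\mapsto(\zeta,0)$. On each end of a vertex $u_v$, choose the coordinate $\zeta=s+it$ so that $u_v-(\zeta,0)$ decays.

For each puncture, add to the slice of complex structures one complex parameter which stretches and twists a fixed annulus at the start of the end. These parameters replace the translations and rotations of the ends. So the variations $\eta$ of the map may be required to decay, with weight $e^{\delta|s|}$, for a small $\delta<\delta_0$. On each cylindrical vertex, fix the height of one point. The linearization $D_v$ is then an isomorphism.

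Raise the upper vertices by $h$ relative to the lower ones. Join the ends of each edge by identifying both domain coordinates with $w$. This gives a neck $|s|\le\ell$, with $\ell\to\infty$ as $h\to\infty$. Interpolate the two maps on $|s|\le1$.

Give the neck the weight $e^{\delta(\ell-|s|)}$, and impose
$$\int_{\{0\}\times S^1}\eta_w\,dt=0\tag{5.1}$$
on the $w$-component of $\eta$. Keep all the finite-dimensional parameters and conditions of the vertices.

By Lemma 3.3, the terms (3.1) are exactly those of the vertices, as functions of the restriction to a fixed compact set. So the error of the preglued map tends to zero. Since the weights are at least $1$, the derivative of the equation is continuous, uniformly in $h$. The linearization $D_h$ has index zero: each edge adds $2$ because both its ends were weighted, and (5.1) subtracts $2$.

*Uniform invertibility.* Suppose $\|x_h\|=1$ and $D_hx_h\to0$. A subsequence converges on compact sets to an element of $\bigoplus\ker D_v=0$. After cutting off, we may therefore assume that $x_h$ is supported deep in the necks and ends.

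There $D_h$ is close to the translation-invariant operator $\partial_s-\mathbf A$, and $\ker\mathbf A$ consists of the constants in the $w$-direction. On the other eigenspaces the operator has a uniformly bounded inverse, because $\delta$ is less than the spectral gap. On $\ker\mathbf A$, condition (5.1) gives $\eta(s)=\int_0^s\partial_s\eta$, so Young's inequality gives
$$\|e^{-\delta|s|}\eta\|_{L^2}\le\delta^{-1}\|e^{-\delta|s|}\partial_s\eta\|_{L^2}.$$
On the ends, integrate from infinity instead. With elliptic estimates this gives $\|x_h\|\to0$, a contradiction.

The inverse function theorem now gives a unique solution $u_h$ in a ball of fixed radius. It is transverse, has the sign given by linear gluing, and tends to $b$. It lies in $S$ because $S$ is open.

*Surjectivity.* Let unbroken solutions $u_j$ converge to $b$. Their stabilized domains are obtained by plumbing surfaces in the slices, and the heights of the chosen points, or $\tau_j$, determine $h_j$.

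Normalize the coordinate on each neck so that (5.1) holds. This determines the two stretching parameters of the edge. Do the same on each end by requiring decay. The $u_j$ are holomorphic on the necks and ends. So (F2) and convergence on compact sets show that these parameters tend to zero, as does the weighted distance from the preglued map. Thus $u_j=u_{h_j}$ for large $j$.

The number $h$ is determined by the solution, since $b$ has no automorphisms. ∎

## 6. Construction of the algebras

### 6.1. Hamiltonians and potentials

For each good orbit, let $q_\gamma$ and $p_\gamma$ be dual generators of $\mathfrak o_\gamma$ and $\mathfrak o_\gamma^\vee$. Give $t_x$ the parity of $\operatorname{codim}x$, and let $\hbar$ be even.

For targets $y^\pm$, let $\mathcal D$ be the space of series in the $p$-variables of $y^+$ whose coefficients are polynomials over $\mathbb R[[t,\hbar]]$ in the $q$-variables of $y^-$. A *generating function* is a formal real combination of monomials $\hbar^{g-1}t_{x_1}\cdots t_{x_m}q^{\Gamma^-}p^{\Gamma^+}$ of allowed types.

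To compose series over a middle target, define $f\star g$ by replacing $p_\gamma$ in $f$ by $\hbar m_\gamma\,\partial/\partial q_\gamma$, applying the result to $g$, and setting the middle $q$-variables to zero. For even generating functions $F',F$, define $F'\diamond F$ and $f\cdot g$ by
$$e^{F'}\star e^F=e^{F'\diamond F},\qquad (fe^{F'})\star(ge^F)=(f\cdot g)\,e^{F'\diamond F}.$$
By Wick's formula, $F'\diamond F$ is a sum over connected graphs, and $f\cdot g$ is a sum over graphs each of whose components contains $f$ or $g$. Since gaps are nonnegative, only finitely many graphs contribute when the $p$-action and the order in $(t,\hbar)$ are bounded.

Write $\mathcal D_F$ for $\mathcal D$ regarded as $\mathcal De^F$, and $1_F$ for its element $1$. We have obtained associative products $\mathcal D_{F'}\times\mathcal D_F\to\mathcal D_{F'\diamond F}$, separately continuous for the filtration by $p$-action.

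The unit for $\diamond$ is $F_{\rm id}=\hbar^{-1}\sum q_\gamma p_\gamma/m_\gamma$. The algebra $\mathcal W=\mathcal D_{F_{\rm id}}$ is the Weyl algebra, with $[p_\gamma,q_\gamma]=m_\gamma\hbar$.

A *Hamiltonian* is an odd generating function $H$ of a cylindrical target with $H\cdot H=0$. A *potential* from $H^+$ to $H^-$ is an even generating function, over $\mathbb R$ or over $\Lambda$, with
$$dF+H^-\cdot1_F-1_F\cdot H^+=0.\tag{6.1}$$
*Homotopy* is the equivalence relation generated by identifying the two ends of a potential over $\Lambda$.

A potential defines a differential on $\mathcal D_F$:
$$Df=df+(dF)f+H^-\cdot f-(-1)^{|f|}f\cdot H^+ .$$
The terms in which $f$ is not connected to $H^\pm$ cancel by (6.1), so no negative power of $\hbar$ occurs. The Leibniz rule holds and $D1_F=0$. On $\mathcal W$ we have $D=[H,\cdot\,]$.

Hamiltonians, potentials, homotopies and $\diamond$ also make sense *at level $N$*, that is, after discarding all types of higher level.

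### 6.2. The counts

For regular data, (F3) assigns a signed monomial $q^{\Gamma^-}p^{\Gamma^+}$ to each solution with $d=0$ and good asymptotic orbits. Multiply it by the weight and by $\hbar^{g-1}/|\operatorname{Aut}|$, and sum over isomorphism classes. Call the sum $H$ for a cylindrical target and $F$ for a concordance. If the zero coefficient vector is regular, these are the unperturbed counts of [EGH00].

**Proposition 6.1.** *At level $N$, after fixing the overall sign of $H$, the following hold.*

1. *$dH=\pm H\cdot H$. In particular, $H$ is a Hamiltonian for constant data.*
2. *$F$ is a potential from $H^+$ to $H^-$.*
3. *Take constant regular data on $X^\pm$ which agree on $y^0$ and are small for the stretching family. For large $\tau$ they are regular on $X_\tau$, and $F_\tau=F^-\diamond F^+$.*

*Proof.* Fix a type, with orderings and asymptotic markers, and consider the solutions with $d=1$. They have no nodes. By (4.3), their broken limits are finitely many buildings of kind (A) or (B). Remove the arcs $h>h_0$ of Proposition 5.1. The rest is compact. As in Lemma 4.2, a small change of coefficients makes it transverse without changing the counts on its boundary.

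In each chart we now have finitely many oriented one-manifolds with weights. The weighted integral over them of a one-form $f\,df'$, where $f,f'$ are functions of the unlabelled curve, does not depend on the chart or on $I$. Apply Stokes' theorem to each member of a partition of unity and sum. The total weight of the boundary is then zero.

One part of the boundary comes from faces of the cells in (4.2). These chains are closed and (4.1) does not depend on the simplices, so this part contributes $dH$ or $dF$.

The other part counts the buildings of kind (A) or (B). By Lemmas 3.3 and 4.1, these are all the ways of joining solutions with $d=0$, and their weights multiply. An edge over a bad orbit contributes zero, because rotating its decoration reverses the sign. An edge over a good orbit contributes $m_\gamma$, a contraction of orientation lines, and one factor $\hbar$. This is Wick's formula.

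In case (A) we obtain the connected part of $H\cdot H$, and the disconnected part vanishes because $H$ is odd. In case (B) we obtain $H^-\cdot1_F-1_F\cdot H^+$. The two signs are opposite because the cylindrical vertex escapes downward in one term and upward in the other. All other signs follow the Koszul rule by (F3), up to one overall convention in each case. This proves (1) and (2).

For (3), (4.3) shows that every limit of critical solutions as $\tau\to\infty$ is of kind (C). Apply Proposition 5.1 and count as above. ∎

### 6.3. The cohomology groups

For $\kappa,C,n\ge0$, take the span of the monomials of $\mathcal D_F$ with $A(q)-A(p)\le\kappa$. Divide by the monomials with $A(p)>C$ or with order greater than $n$ in $(t,\hbar)$, and call the quotient $\mathcal D_F(\kappa,C,n)$.

Since gaps are nonnegative, this is a finite-dimensional complex, and multiplication by $1_{F'}$ on either side preserves the indices. These complexes and maps depend only on the truncations at any level $N\ge\max(\kappa+C,n+1)$.

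Let $H$ be a Hamiltonian defined at all levels, as constructed in Section 7. Following [Is18], put
$$H^*_{\rm SFT}=\varprojlim_C\varinjlim_\kappa\varprojlim_nH^*\bigl(\mathcal W(\kappa,C,n)\bigr).$$
Define $H^*_{\rm RSFT}$ by the same formula for $\mathcal P=\mathcal W/\hbar\mathcal W$, which has the Poisson bracket $\hbar^{-1}[\cdot,\cdot]$. Define $H^*_{\rm CH}$ by also setting $C=0$. It is the cohomology of the differential algebra $\mathbb R[[t]][q]$.

Let $\mathcal W_{>C}$ denote the terms of $p$-action greater than $C$. By finite-dimensionality, the two inner limits equal $H^*(\mathcal W/\mathcal W_{>C})$. By the Milnor sequence, $H^*(\mathcal W)\to H^*_{\rm SFT}$ is onto. Its kernel consists of the classes of cycles which are limits of boundaries, and this is an ideal by separate continuity. Hence $H^*_{\rm SFT}$ is an algebra, and likewise $H^*_{\rm RSFT}$ is a Poisson algebra.

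## 7. Homotopy and composition

In this section the cycles representing $\overline K^0$ are fixed.

**Lemma 7.1.** *Fix $N$. For small regular coefficients $a^\pm$ on the ends of a concordance $X$, the homotopy class $[X]$ of its potential does not depend on the interior coefficients. For a stretching family and sufficiently small regular $a^+,a^0,a^-$, we have $[X]=[X^-]\diamond[X^+]$.*

*Proof.* Use two regular choices of interior coefficients as the ends of (4.2). By Lemma 4.2, a small common change makes these data regular and preserves the counts at $\theta=0,1$. Proposition 6.1(2) then gives a homotopy.

By Lemma 4.2(1), $[X_\tau]$ is locally constant in $\tau$. It equals $[X]$ at $\tau=0$, as we see by giving the additional patterns coefficient zero. It equals $[X^-]\diamond[X^+]$ for large $\tau$ by Proposition 6.1(3). ∎

Call $U$ *unipotent* if $U-F_{\rm id}$ is an even generating function of the cylindrical target. By induction on complexity, the unipotent series at level $N$ form a real algebraic group $\mathcal U_N$ under $\diamond$. The same induction shows that, for a Hamiltonian $H$, the equation $H'\cdot1_U=1_U\cdot H$ has a unique solution $H'=U_*H$, and that $H'$ is a Hamiltonian.

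*The trivial concordance.* Its potential is unipotent when the coefficients are small enough. Indeed, orbit cylinders are transverse, and by Lemma 3.2(1) no pattern of the ends is active near them. By Lemma 4.1, they are the only solutions of complexity zero when the interior coefficients vanish. Their count persists for very small interior coefficients.

For small regular $a,a'$ on $y$, let $U(a',a)$ be the class of this potential from $H(a)$ to $H(a')$. Lemma 7.1 gives
$$U(a'',a')\diamond U(a',a)=U(a'',a).$$
So $U(a,a)$ is an invertible idempotent, and hence is the class of $F_{\rm id}$. The Hamiltonians $H(a)$ are thus canonically isomorphic in the category whose morphisms are homotopy classes of potentials.

*General concordances.* For $\lambda^+>\lambda^-$, define $[X]$ using sufficiently small end coefficients, and transport it by these isomorphisms. Lemma 7.1 with one trivial factor shows that the result depends neither on these coefficients nor on $X$. These classes are compatible with composition. By the uniqueness in Lemma 4.1, they do not depend on the isolating sets and are compatible with truncation from level $N+1$ to level $N$.

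*Passing to all levels.* Choose one Hamiltonian $H_N=H(a_N)$ at each level. The truncation of $H_{N+1}$ is identified with $H_N$ by a unipotent potential. Lift it arbitrarily to $U\in\mathcal U_{N+1}$, and replace $H_{N+1}$ by $U_*H_{N+1}$. Inductively, the $H_N$ become the truncations of a single Hamiltonian $H$. We call it a *Hamiltonian of $y$*, and transport the classes $[X]_N$ accordingly.

The targets $y$ and $cy$ have the same curves and patterns, and their notions of level are cofinal in each other. So $H$ also serves for $cy$. For $c<1$, the constant $J$ is a concordance from $y$ to $cy$, and its class is that of $F_{\rm id}$ at every level.

**Lemma 7.2.** *If $\lambda^+>\lambda^-$, there is a potential $F$ from $H^+$ to $H^-$ whose truncation lies in $[X]_N$ for every $N$.*

*Proof.* It suffices to lift homotopies from level $N$ to level $N+1$ with a prescribed initial point. For then every representative of $[X]_N$ lifts to a representative of $[X]_{N+1}$.

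Write a homotopy as $F_\theta+d\theta\,K_\theta$, and lift $K_\theta$ arbitrarily. The $d\theta$-part of (6.1) is an ordinary differential equation for $F_\theta$. It expresses the derivative of each coefficient through coefficients of smaller complexity, so it is solvable on $[0,1]$.

The equation has the form $\partial_\theta e^{F}=[\hat D,K]e^F$, where $\hat D$ is the difference of the left action of $H^-$ and the right action of $H^+$, and $\hat D^2=0$. Thus $\hat De^F$ satisfies the same linear equation. It vanishes initially, so it vanishes for all $\theta$. This is the remaining part of (6.1). ∎

## 8. Independence

### 8.1. Change of the contact form and of the perturbation

Call a system of vector spaces $M(\kappa,C,n)$ *negligible* if there is $k\ge1$ such that, for all $\kappa$ and $C$, some $\kappa'$ makes
$$M(\kappa,kC,n)\to M(\kappa',C,n)$$
zero for every $n$. Negligible systems are closed under subquotients and extensions.

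Call a map between the systems of complexes of Section 6.3 an *equivalence* if its kernel and cokernel on cohomology are negligible. An equivalence induces a pro-isomorphism, in $C$, of the towers $\varinjlim_\kappa\varprojlim_nH^*$. It therefore induces isomorphisms on their inverse limits, on their terms with $C=0$, and, by the Milnor sequence, on the cohomology of the untruncated complexes.

**Proposition 8.1.** *Let $F$ be as in Lemma 7.2. The chain maps*
$$i^+:\mathcal W^+\to\mathcal D_F,\ f\mapsto1_F\cdot f,\qquad i^-:\mathcal W^-\to\mathcal D_F,\ f\mapsto f\cdot1_F$$
*are equivalences. The same holds modulo $\hbar$.*

*Proof.* *Homotopies.* Let $\tilde F$ be a potential over $\Lambda$. On $\mathcal D_{\tilde F}(\kappa,C,n)$ the differential has the form $D_\theta+d\theta(\partial_\theta+B_\theta)$, with finite matrices $D_\theta$ and $B_\theta$. The operator $\partial_\theta+B_\theta$ maps the functions vanishing at an endpoint bijectively onto all functions. So evaluation at either endpoint is a quasi-isomorphism. It commutes with products and with changes of indices.

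Consequently, if $F$ and $F'$ are homotopic at every level, multiplication by $1_F$ and by $1_{F'}$ induce isomorphic maps on cohomology over any finite set of indices. Each condition in the definition of negligibility involves only two indices. So one of these multiplications is an equivalence if the other is.

*Rescaling.* Regard $F_{\rm id}$ as a potential from $y$ to $cy$, with $c<1$. Multiplication by $1_{F_{\rm id}}$ on either side is the identity on series, and only rescales the $q$-actions or the $p$-actions. So the identity also defines a chain map in the opposite direction, from the index $(\kappa,C/c,n)$ to $(\kappa',C,n)$, for large $\kappa'$. Hence these multiplications are equivalences.

*The general case.* Choose $c$ with $\lambda^->c\lambda^+$. Lemma 7.2 gives potentials $F_2$ from $y^-$ to $cy^+$ and $F_3$ from $cy^+$ to $cy^-$. Both $F_2\diamond F$ and $F_3\diamond F_2$ are homotopic to $F_{\rm id}$ at every level. So in the sequence of left multiplications
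$$\mathcal W^+\to\mathcal D_F\to\mathcal D_{F_2\diamond F}\to\mathcal D_{F_3\diamond F_2\diamond F},$$
both composites of two consecutive maps are equivalences. Modulo negligible systems, the middle map then has a left and a right inverse on cohomology. Hence all three maps are equivalences, including $i^+$.

For $i^-$, use right multiplications and concordances above $y^+$. The same proof works modulo $\hbar$. ∎

Put $\Phi=(i^-)^{-1}i^+:H^*(\mathcal W^+)\to H^*(\mathcal W^-)$. It is characterized by $1_F\cdot f=\Phi(f)\cdot1_F$. Therefore
$$1_F\cdot fg=\Phi(f)\cdot1_F\cdot g=\Phi(f)\Phi(g)\cdot1_F,$$
and $\Phi$ is an isomorphism of algebras. It descends to $H^*_{\rm SFT}$. The same argument gives algebra isomorphisms of $H^*(\mathcal P)$, $H^*_{\rm RSFT}$ and $H^*_{\rm CH}$.

**Lemma 8.2.** *The isomorphism of $H^*(\mathcal P)$, and hence that of $H^*_{\rm RSFT}$, preserves the Poisson bracket.*

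*Proof.* Let $f^\pm,g^\pm$ be cycles modulo $\hbar$, with $i^-f^--i^+f^+=Da$ and $i^-g^--i^+g^+=Db$ modulo $\hbar$. Adjoin variables $\varepsilon,\varepsilon'$ of square zero and of suitable parities, and put
$$\tilde H^\pm=H^\pm+\hbar^{-1}(\varepsilon f^\pm+\varepsilon'g^\pm),\qquad\tilde F=F+\hbar^{-1}(\pm\varepsilon a\pm\varepsilon'b).$$
Let $M=\tilde H^-\cdot1_{\tilde F}-1_{\tilde F}\cdot\tilde H^+$. For the right choice of signs, the hypotheses say that $M=\hbar^{-1}\varepsilon\varepsilon'm+O(1)$ for some $m$. By associativity,
$$\tilde H^-\cdot M+M\cdot\tilde H^+=(\tilde H^-)^2\cdot1_{\tilde F}-1_{\tilde F}\cdot(\tilde H^+)^2.$$

On the left, the graphs in which $M$ is not connected to $\tilde H^\pm$ sum to the ordinary square of the odd series $M$, which is zero. So the coefficient of $\hbar^{-1}\varepsilon\varepsilon'$ on the left is $\pm Dm$. On the right it is $\pm(i^-\{f^-,g^-\}-i^+\{f^+,g^+\})$. This difference is therefore exact. ∎

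On the three groups of Theorem 1.1, $\Phi$ does not depend on the choice of $F$. Indeed, $\Phi(f)=f'$ means that for each $C$ there is $\kappa$ such that $i^+f-i^-f'$ vanishes in $H^*(\mathcal D_F(\kappa,C,n))$ for all $n$. By the first step of the proof of Proposition 8.1, each of these conditions depends only on some $[X]_N$.

The characterization of $\Phi$ shows that it respects composition, and that it is the identity from $y$ to $cy$. For arbitrary $y$ and $y'$, use $\Phi$ from $y$ to $cy'$ with $c$ small. The result does not depend on $c$, and these isomorphisms form a transitive system. This covers changes of $\lambda$, of $J$, of the lists of patterns and of the coefficients.

### 8.2. Change of the cycles

Let $H^0$ and $H^1$ be Hamiltonians of the same $y$, for two choices of cycles representing $\overline K^0$. Join the cycles by chains as in (4.2).

At level $N$, choose small constant coefficients making these data regular. Proposition 6.1(1) gives $H_\theta+d\theta\,K_\theta$ with $\partial_\theta H_\theta=\pm[K_\theta,H_\theta]$. The right side is the infinitesimal action of $\mathcal U_N$. Hence the set $T_N\subset\mathcal U_N$ of elements carrying $H^0$ to $H^1$ at level $N$ is nonempty.

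The set $T_N$ is a coset of the stabilizer of $H^0$, which is a real algebraic group. The images in $\mathcal U_N$ of the stabilizers at higher levels form a decreasing sequence of Lie subgroups with finitely many components. This sequence is eventually constant, and so is the sequence of images of the $T_{N'}$. Therefore $\varprojlim T_N\neq\emptyset$.

An element $U$ of this limit is a unipotent potential from $H^0$ to $H^1$. It is invertible under $\diamond$, so its maps $i^\pm$ are isomorphisms of complexes at every index. As in Section 8.1, it induces isomorphisms of all three algebras, preserving the Poisson bracket.

Thus the three algebras depend, up to isomorphism, only on $(Y,\xi,\overline K^0)$. This completes the proof of Theorem 1.1. ∎
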